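# Removable sets for Lipschitz harmonic functions on Carnot groups: the sharp gauge, self-similar sets, and the failure of Vitushkin's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chousionis, Magnani and Tyson showed that $Q-1$ is the critical dimension for removability in a Carnot group of homogeneous dimension $Q$, and constructed particular removable self-similar sets of that dimension. We find the sharp Hausdorff gauge in every non-abelian Carnot group, and we prove that all separated self-similar sets of dimension $Q-1$ are removable. We also show that the Euclidean characterization of removability by pure unrectifiability fails. Every non-abelian Carnot group contains a non-removable, purely unrectifiable set of finite measure which is bi-Lipschitz equivalent to a removable set. The first Heisenberg group contains a removable piece of an intrinsic Lipschitz graph, which answers a question of Chousionis, Li and Young.

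## 1. Introduction

Let $G$ be a Carnot group with horizontal layer $V_1$, Carnot–Carathéodory distance $d$ and homogeneous dimension $Q\ge3$. Put $s=Q-1$. Let $\nabla$ be the horizontal gradient and $L=\sum X_i^2$ the sub-Laplacian. "Harmonic" means $L$-harmonic.

A compact set $E$ is *removable* if every function that is Lipschitz on a domain $\Omega\supset E$ and harmonic on $\Omega\setminus E$ is harmonic on $\Omega$. A closed set $E$ is *$s$-regular* if $\mathcal H^s(E\cap B(x,r))\approx r^s$ for $x\in E$ and $0<r<\operatorname{diam}E$.

### Previous results

In $\mathbb R^n$, a compact set of finite $\mathcal H^{n-1}$ measure is removable if and only if it is purely unrectifiable. This form of Vitushkin's conjecture is due to David–Mattila [DM] and Nazarov–Tolsa–Volberg [NTV]. For gauges $h(r)=r^{n-1}\theta(r)$, the sharp condition under which $\mathcal H^h(E)>0$ forces non-removability is $\int_0\theta^2\,dr/r<\infty$; see [ENV, EV].

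In Carnot groups, the best results we know of are the following.

* Chousionis, Magnani and Tyson [CMT], extending Chousionis–Mattila [CM], proved that $\mathcal H^s$-null sets are removable and that sets of dimension greater than $s$ are not. They constructed special removable self-similar sets with $0<\mathcal H^s<\infty$, and asked how far this class can be extended [CMT, §5]. Further criteria for singular integrals on self-similar sets are in [CU].
* In step two, sets of positive measure in suitable intrinsic $C^{1,\alpha}$ graphs are not removable (Chousionis–Fässler–Orponen [CFO], Chousionis–Li–Zhang [CLZ]).
* Boone [Boo] characterized removability by the vanishing of a capacity.
* Chousionis, Li and Young found intrinsic Lipschitz graphs in the first Heisenberg group $\mathbb H$ on which the Riesz transform is unbounded. They asked whether a compact subset of positive measure of an intrinsic Lipschitz graph can be removable [CLY, Question 1.6].

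### New results

Call $\theta>0$ *slowly varying* if $\theta(\lambda r)/\theta(r)\to1$ as $r\to0$, locally uniformly in $\lambda>0$.

**Theorem A.** *Let $G$ be non-abelian. Let $h(r)=r^s\theta(r)$ be continuous and increasing near $0$, with $\theta$ slowly varying.*

1. *If $\int_0\theta(r)\,dr/r<\infty$, no compact set with $\mathcal H^h>0$ is removable.*
2. *If $\int_0\theta(r)\,dr/r=\infty$, there is a removable compact set $K$ with $0<\mathcal H^h(K)<\infty$.*

Part 1 is a routine estimate, and the content of the theorem is its sharpness. The case $\theta=1$ is [CMT, Theorem 1.2]. For $\theta=(\log 1/r)^{-a}$ the threshold is $a=1$, whereas in $\mathbb R^n$ it is $a=1/2$.

A *weak tangent* of $E$ is a Kuratowski (local Hausdorff) limit of sets $\delta_{1/r_j}(x_j^{-1}E)$, where $x_j\in E$ and $r_j\to0$. A *similarity* is a composition of a left translation, a dilation and an isometric graded automorphism.

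**Theorem B.** *Let $E\subset G$ be compact, $s$-regular and not removable. Then either a vertical hyperplane is a weak tangent of $E$, or for every unit $X\in V_1$ some weak tangent contains the line $\exp(\mathbb RX)$.*

*Consequently, a self-similar set of dimension $s$ that satisfies the open set condition and contains no horizontal segment is removable. In particular, every self-similar set of dimension $s$ with disjoint pieces is removable.*

**Theorem C.** *Every non-abelian $G$ contains bi-Lipschitz equivalent compact sets $K_0,K_1$, with $0<\mathcal H^s(K_i)<\infty$, such that $K_0$ is removable and $K_1$ is not. Both sets meet every $s$-regular set in an $\mathcal H^s$-null set.*

Intrinsic Lipschitz graphs over vertical hyperplanes are $s$-regular [FS], so $K_1$ is purely unrectifiable. Thus the theorem of [NTV] fails in every non-abelian Carnot group, and no bi-Lipschitz invariant condition can replace it.

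**Theorem D.** *There is an intrinsic Lipschitz graph in $\mathbb H$ whose part over the closed unit square is removable. This part has positive finite $\mathcal H^3$ measure. The graph can be taken to be a $C^1_{\mathbb H}$ surface with arbitrarily small intrinsic Lipschitz constant.*

So in $\mathbb H$ both implications of Vitushkin's conjecture are false.

## 2. Preliminaries

We use exponential coordinates, and balls are closed. The map $\delta_{-1}$, which acts by $(-1)^i$ on the $i$-th layer, is an isometric automorphism preserving $L$. For $v\in V_1$, let $\ell_v(p)$ be the inner product of $v$ with the first-layer coordinate of $p$. It is a harmonic homomorphism with gradient $v$.

We use the following standard facts (see [BLU]). Distributional solutions of $Lu=0$ are smooth. Continuous subsolutions satisfy the weak and strong maximum principles. Every point has a bounded neighbourhood on which the Dirichlet problem is solvable. Also, a function on $G$ has a Lipschitz representative exactly when its distributional horizontal gradient is bounded.

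The fundamental solution $\Gamma$ of $-L$ is positive, smooth off $0$ and $(2-Q)$-homogeneous. It is invariant under inversion and under $\delta_{-1}$. Put $k(x,\xi)=(\nabla\Gamma)(\xi^{-1}x)$. Horizontal derivatives of $k$ in either variable are $(-Q)$-homogeneous functions of $\xi^{-1}x$. Hence
$$|k(x,\xi)|\le \frac{C}{d(x,\xi)^{s}},\qquad |k(x,\xi)-k(x',\xi')|\le C\,\frac{d(x,x')+d(\xi,\xi')}{d(x,\xi)^Q},\tag{2.1}$$
the second bound holding when $d(x,x')+d(\xi,\xi')\le d(x,\xi)/2$.

For a compactly supported distribution $T$, let $\mathcal UT$ be its potential with kernel $\Gamma(\xi^{-1}x)$, so that $-L\,\mathcal UT=T$. The next lemma is Vitushkin's localization argument; compare [Boo].

**Lemma 1.** *Let $u$ be $1$-Lipschitz on $\Omega$, let $T=-Lu$, and let $\chi\in C_c^\infty(\Omega)$. Then $\mathcal U(\chi T)$ is Lipschitz on $G$. If $\chi$ is supported in a ball of radius $r$ and $|\chi|+r|\nabla\chi|+r^2|L\chi|\le M$, the Lipschitz constant is at most $CM$.*

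*Consequently, $E$ is non-removable if and only if it supports a distribution $T$ with $T(1)\ne0$ and $\mathcal UT$ Lipschitz.*

*Proof.* Subtract a constant so that $u$ vanishes at a point of $\operatorname{spt}\chi$. Then $\chi T=-L(\chi u)+g$, where $g=2\nabla\chi\cdot\nabla u+uL\chi$. So $\mathcal U(\chi T)=\chi u+\mathcal Ug$. By (2.1), $|\nabla\mathcal Ug|\le Cr\|g\|_\infty\le CM$. For the last statement, choose $\chi$ with $T(\chi)\neq0$. ∎

## 3. Proof of Theorem B

We study the linear functions that touch blow-ups of a Lipschitz potential from above. We use the flow-invariance theorem of Bony and Brezis [Bon, Br]:

> Let $Z$ be closed and $V$ a smooth vector field. Suppose $V\phi(z)\ge0$ whenever $\phi$ is smooth and $\phi|_Z$ has a local minimum at $z$. Then $Z$ is invariant under the forward flow of $V$.

In this section $|p|$ is a Euclidean norm extending the norm of $V_1$.

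**Step 1: a compact family.** Let $U$ be Lipschitz on $G$, with $T=-LU\ne0$ supported in $E$. Take a partition of unity $\psi_i$ near $E$, with $|\nabla\psi_i|\le C/r$, subordinate to boundedly overlapping balls $B_i$ of radius $r$ centred on $E$. Then
$$|T(\phi)|=\Big|\sum_i\int\nabla U\cdot\nabla(\psi_i\phi)\Big|\le C\sum_i r^s\big(\sup_{B_i}|\phi|+r\|\nabla\phi\|_\infty\big).$$
Letting $r\to0$ gives $|T(\phi)|\le C\int_E|\phi|\,d\mathcal H^s$. So $T=f\,\mathcal H^s|_E$ with $f$ bounded. After multiplying $U$ by a constant, $f$ has a Lebesgue point $x_0$ with $f(x_0)=1$.

Write $u_{x,r}(p)=(u(x\delta_rp)-u(x))/r$. Let $\mathcal F$ be the family of functions $u$ on $G$ such that:

* $u(0)=0$ and $\operatorname{Lip}u\le\operatorname{Lip}U$;
* $\mu_u=-Lu$ is a positive measure whose support $E_u$ is a weak tangent of $E$ (so $0\in E_u$);
* $\mu_u(B(x,r))\ge cr^s$ for all $x\in E_u$ and $r>0$, where $c$ is the lower regularity constant of $E$.

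The lower bound ensures that weak convergence of such measures implies Kuratowski convergence of their supports. Hence the subsequential limits of $U_{x_0,r}$, as $r\to0$, belong to $\mathcal F$. Limits of weak tangents are weak tangents, so $\mathcal F$ is compact under locally uniform convergence. It is invariant under $u\mapsto u_{x,r}$ for $x\in E_u$.

Let
$$S=\{v\in V_1:\ u\le\ell_v\text{ on }G\text{ for some }u\in\mathcal F\}.$$
This set is compact. Blowing up at $x$ gives:

(∗) If $u\in\mathcal F$, $\phi$ is smooth, and $u-\phi$ has a local maximum at $x\in E_u$, then $\nabla\phi(x)\in S$.

The set $S$ is nonempty. Indeed, take $u\in\mathcal F$, and let $H$ solve the Dirichlet problem with data $u$ in a bounded neighbourhood of $0$. Then $u-H$ is superharmonic and not identically zero, so it attains a positive maximum on a compact set. If that set missed $E_u$, it would be open by the strong maximum principle, which is impossible. So (∗) applies.

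**Step 2: an extremal contact set contains a ray.** Fix a unit $X\in V_1$. Choose $v\in S$ maximizing $v\cdot X$, and $u\in\mathcal F$ with $g:=\ell_v-u\ge0$. Let $Z=\{g=0\}$, so that $0\in Z$.

Suppose $\phi|_Z$ has a local minimum at $z$, with $\phi(z)=0$ and $X\phi(z)>0$. Put $\psi=\phi-M\phi^2+|p-z|^4$ with $M$ large. On a small ball $B$ about $z$ we have $L\psi<0$ and $X\psi>0$, and $\psi>0$ on $(Z\cap B)\setminus\{z\}$.

For small $\epsilon>0$, the function $-g-\epsilon\psi$ is negative on $\partial B$ and vanishes at $z$. So it has an interior maximum, at a point $x$. Off $E_u$ it is smooth with positive sub-Laplacian, so $x\in E_u$. By (∗), $v+\epsilon\nabla\psi(x)\in S$, which contradicts the choice of $v$.

The flow-invariance theorem, applied to $-X$, now shows that $Z$ contains the ray $\{\exp(-tX):t\ge0\}$. If this ray lies in $E_u$, blowing up at $\exp(-X)$ gives a weak tangent containing $\exp(\mathbb RX)$. Otherwise $g$ vanishes at a point near which it is harmonic, and hence $g$ vanishes on an open set. We show that in this case a vertical hyperplane is a weak tangent.

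**Step 3: the flat case.** We adapt a standard free boundary argument; see [CS].

The set $Y=\overline{\{g>0\}}$ is neither empty nor all of $G$. By Chow's theorem it is not invariant under all horizontal flows. So there is a smooth $\phi$ such that $\phi|_Y$ has a local minimum at a point $y$ with $\nabla\phi(y)\ne0$. Near $y$, the function $g$ vanishes where $\phi<\phi(y)$. Thus $g(y)=0$, and $y\in E_u$ by the strong maximum principle.

Let $\nu=\nabla\phi(y)/|\nabla\phi(y)|$ and $\ell=\ell_\nu$. Blowing up at $y$ shows that the compact family
$$\mathcal G=\{g=\ell_v-u:\ u\in\mathcal F,\ g\ge0,\ g=0\text{ on }\{\ell\le0\}\}$$
is nonempty. The functional $\sup_{\ell>0}g/\ell$ is finite, positive and lower semicontinuous on $\mathcal G$. Let $g$ now be a minimizer, with value $\alpha$. The function $w=\alpha\ell-g$ is nonnegative and superharmonic on $\{\ell>0\}$, so it is either positive or identically zero there.

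Suppose $w>0$. For large $M\geq1$, the function $b=\ell+M\ell^2-|p|^2$ is subharmonic on $V=\{\ell>0,\ |p|<1\}$. The part of $\partial V$ where $b>0$ is relatively compact in $\{\ell>0\}$. So there is $c'>0$ such that $w(qp)\ge c'b(p)$ for all $p\in\partial V$ and all $q\in\{\ell=0\}$ with $|q|\le1$. By the maximum principle the same holds for $p\in V$.

Taking $p=\exp(t\nu)$ gives $g\le(\alpha-c')\ell$ near $0$ in $\{\ell>0\}$. A blow-up of $g$ at $0$ then contradicts minimality. Hence $g=\alpha\max(\ell,0)$, and the corresponding weak tangent is $\{\ell=0\}$.

**Step 4: self-similar sets.** Let $K$ be self-similar of dimension $s$ and satisfy the open set condition. Then $K$ is $s$-regular, and each $K\cap B(x,r)$, for small $r$, is covered by boundedly many similar copies of $K$ with ratios comparable to $r$; see [BR]. By compactness, the part of any weak tangent in the open unit ball is covered by finitely many similar copies of $K$.

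If $K$ is not removable, then in either alternative some weak tangent contains a horizontal line through $0$. One of the finitely many closed copies then contains a horizontal segment, and so does $K$. Finally, if the pieces of $K$ are disjoint, then $K$ satisfies the open set condition and is totally disconnected. ∎

## 4. Cantor sets with drift

In $\mathbb R^n$ the kernel $k$ is antisymmetric, so a configuration of charges exerts no net force on itself. In a non-abelian group it can do so. This is the source of Theorems A and C.

Given $c_0\in(0,1)$, a *pattern* is a list $P=(p_1,\dots,p_N)$ of points of $B(0,1/2)$ with $d_{ij}:=d(p_i,p_j)\ge c_0N^{-1/Q}$ for $i\ne j$. Counting points in dyadic annuli gives
$$\frac1N\sum_{j\ne i}d_{ij}^{-s}\le C,\qquad \frac1N\sum_{j\ne i}d_{ij}^{-Q}\le C\log N.\tag{4.1}$$
Define the forces and the *drift* of $P$ by
$$f_i(P)=\frac1N\sum_{j\ne i}k(p_i,p_j),\qquad D(P)=\frac1N\sum_if_i(P).$$
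Then $|f_i(P)|\le C$. In this section constants do not depend on $N$ unless indicated.

**Lemma 2.** *Let $G$ be non-abelian. There are $c_0,\kappa\in(0,1)$ such that, for every $N$ divisible by $4$, some pattern has $|D(P)|\ge\kappa$. If no nonzero element of $V_1$ is central, the constants can be chosen so that for every unit $X\in V_1$ some pattern has $D(P)\cdot X\ge\kappa$.*

*Proof.* Let $k^*(p)=k(p,0)+k(0,p)$. Since $\Gamma(p^{-1})=\Gamma(p)$,
$$X\cdot k^*(p)=\frac{d}{dt}\Big|_{t=0}\Gamma\big(\exp(-tX)\,p\,\exp(tX)\big).$$
If $X$ is not central, one of these conjugation orbits is a nonconstant polynomial curve, and hence is unbounded. Since $\Gamma$ is positive and tends to $0$ at infinity, $X\cdot k^*\not\equiv0$.

Also $k^*$ is homogeneous and $k^*\circ\delta_{-1}=-k^*$. So there are $\kappa>0$ and $p$ with $d(0,p)=1/4$ and $X\cdot k^*(p)\ge8\kappa$. If no unit $X$ is central, compactness of the unit sphere of $V_1$ makes $\kappa$ uniform.

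Fix a small $a>0$, and a ball in $B(0,a)$ disjoint from its image under $\delta_{-1}$. For $c_0$ small, this ball contains $N/4$ points that are $c_0N^{-1/Q}$-separated. Let $R$ consist of these points and their images under $\delta_{-1}$, and let $P=R\cup pR$.

Since $k(\delta_{-1}x,\delta_{-1}\xi)=-k(x,\xi)$, the pairs within $R$ contribute zero to $D(P)$. By left invariance, so do the pairs within $pR$. The other pairs contribute $k^*(p)/4+O(a)$. ∎

Put $\rho=2N^{-1/s}$. Since $s<Q$, we can fix $N$, divisible by $4$, so large that
$$\rho\le c_0N^{-1/Q}/100,\qquad N\rho^Q\le1/2,$$
and $\rho\log N$ is as small compared with $\kappa$ as is needed below.

**The construction.** Consider words $w$ in the letters $1,\dots,N$, and put $m_w=N^{-|w|}$. Suppose each word is assigned a pattern $P_w=(p_i^w)$ and a number $\theta_w>0$, with
$$1/4\le\theta_{wi}/\theta_w\le4.\tag{4.2}$$
Define radii, centres and balls by
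$$m_w=\theta_wr_w^s,\qquad x_\emptyset=0,\qquad x_{wi}=x_w\delta_{r_w}(p^w_i),\qquad B_w=B(x_w,r_w).$$
Then $\rho/4\le r_{wi}/r_w\le\rho$, and the balls $10B_{wi}$ are disjoint subsets of $B_w$.

Let $K=\bigcap_n\bigcup_{|w|=n}B_w$, and let $\mu$ be the measure on $K$ with $\mu(B_w)=m_w$. The set $K$ is Haar-null because $N\rho^Q\le 1/2$.

Let $y$ be a word, let $i\ne j$, and let $d_{ij}$ refer to $P_y$. By (2.1),
$$|k(x,\xi)-k(x',\xi')|\le C\,\frac{d(x,x')+d(\xi,\xi')}{(r_yd_{ij})^Q}\qquad(x,x'\in3B_{yi},\ \ \xi,\xi'\in3B_{yj}).\tag{4.3}$$

Define
$$v_w=\sum_{|z|=|w|,\ z\ne w}m_z\,k(x_w,x_z).$$
This vector depends only on the data of generations before $|w|$.

**Lemma 3.** *(a) If the data are given and satisfy (4.2) up to generation $|w|$, then*
$$v_{wi}=v_w+\theta_w\big(f_i(P_w)+O(\rho\log N)\big).$$
*(b) If $\theta_w\le1$ and $|v_w|\le1$ for all $w$, then $\mathcal U\mu$ is Lipschitz.*

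*Proof.* Let $x\in2B_w$. For each $z\ne w$ with $|z|=|w|$, let $\nu_z$ be a positive measure on $B_z$ of mass $m_z$. We claim that
$$\Big|\sum_z\int k(x,\xi)\,d\nu_z(\xi)-v_w\Big|\le C\theta_w\rho\log N.\tag{4.4}$$
Group the words $z$ by their last common ancestor $y$ with $w$. If $|y|=|w|-l$, then $r_w,r_z\le\rho^lr_y$. By (4.3), (4.1) and (4.2), this group contributes an error of at most
$$C\theta_y\rho^l\log N\le C\theta_w(4\rho)^l\log N.$$
Summing over $l\ge1$ proves (4.4).

(a) The siblings of $wi$ contribute exactly $\theta_wf_i(P_w)$ to $v_{wi}$. Apply (4.4) to the other terms.

(b) Off $2B_\emptyset$ we have $|\nabla\mathcal U\mu|\le C\theta_\emptyset$. For $x\in2B_\emptyset\setminus K$, take the longest $w$ with $x\in2B_w$. Then $d(x,K\cap B_w)\ge\rho r_w/4$, so $\mu|_{B_w}$ contributes at most $C_N\theta_w$ to $\nabla\mathcal U\mu(x)$. The rest is bounded by (4.4). As $K$ is Haar-null, $\nabla\mathcal U\mu\in L^\infty$. ∎

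Now suppose that all $P_w$ equal one pattern $P$ with $|D(P)|\ge\kappa$. Let $T$ be supported in $K$, with $\mathcal UT$ $1$-Lipschitz. As in Garnett's argument [Ga], we follow the charges of the pieces.

Let $\chi_w$ be a rescaled fixed cutoff, equal to $1$ on $2B_w$ and supported in $3B_w$. Put
$$T_w=\chi_wT,\qquad q_w=T_w(1),\qquad b_w=q_w/m_w.$$
Thus $b_w$ is the mean of the $b_{wi}$. From $T_w(\phi)=\int\nabla\mathcal UT\cdot\nabla(\chi_w\phi)$ we get
$$|q_w|\le Cr_w^s,\qquad |T_w(\phi)-q_w\phi(x_w)|\le Cr_w^Q\operatorname{Lip}(\phi|_{3B_w}).\tag{4.5}$$

**Lemma 4.** *Let $|w|=n<n'$ and $0<\eta\le1$. Suppose $|b_z|\le(1+\eta)|b_w|$ for all descendants $z$ of $w$ with $|z|\le n'$. Let $\bar\theta_l$ and $\theta^*_l$ be the mean and the maximum of $\theta_z$ over the descendants of generation $l$. Then, with constants $A\geq1$ and $C$ depending only on $G$,*
$$|b_w|\sum_{l=n}^{n'-1}\Big(\frac\kappa2\,\bar\theta_l-A\eta\,\theta_l^*\Big)\le C.$$

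*Proof.* We may assume $b_w>0$. Let $z,z'$ run over the descendants of $w$ of generation $n'$. For each $z$, Lemma 1 gives
$$\Big|\sum_{z'\ne z}T_{z'}(k(x_z,\cdot))\Big|=|\nabla\mathcal U(T_w-T_z)(x_z)|\le C.$$
Replace each summand by $q_{z'}k(x_z,x_{z'})$. By (4.5), (4.3) and (4.1), the words $z'$ whose last common ancestor with $z$ has generation $n'-l$ produce an error of at most $C(N\rho^Q)^l\log N$. The sum of these errors over $l\geq1$ is bounded. Multiplying by $m_z$ and summing over $z$, we obtain
$$\Big|\sum_{z\ne z'}m_zq_{z'}k(x_z,x_{z'})\Big|\le Cm_w.\tag{4.6}$$

If $z$ descends from $yi$ and $z'$ from $yj$, with $i\ne j$, then
$$k(x_z,x_{z'})=r_y^{-s}\big(k(p_i,p_j)+O(\rho\, d_{ij}^{-Q})\big).$$
Also $|q_{z'}|\le2b_wm_{z'}$. So the pairs with last common ancestor $y$ contribute to (4.6) the amount
$$m_y\theta_y\Big[\frac1{N^2}\sum_{i\ne j}b_{yj}k(p_i,p_j)+O(b_w\rho\log N)\Big].$$
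By (4.1), the bracket equals
$$b_wD(P)+O\Big(\frac1N\sum_j|b_{yj}-b_w|\Big)+O(b_w\rho\log N).$$
In each generation, the values of $b$ on descendants of $w$ have mean $b_w$ and are at most $(1+\eta)b_w$. Hence the mean of $|b-b_w|$ is at most $2\eta b_w$. Take the inner product with $D(P)/|D(P)|$, sum over $y$, and use (4.6) and the smallness of $\rho\log N$. ∎

## 5. Proofs of Theorems A and C

### Proof of Theorem A

(1) If $\mathcal H^h(E)>0$, Frostman's lemma for doubling gauges [Ho] gives a nonzero measure $\nu$ on $E$ with $\nu(B(x,r))\le h(r)$ for small $r$. By (2.1), $|\nabla\mathcal U\nu|\le C+C\int_0\theta\,dr/r$. So $E$ is not removable.

(2) Fix a small $r_0$ and define $r_n$ by $h(r_n)=N^{-n}h(r_0)$. Use a single pattern with $|D(P)|\ge\kappa$, and for $|w|=n$ put $\theta_w=\theta_n:=\theta(r_n)/h(r_0)$. Then $r_w=r_n$.

By slow variation, $r_{n+1}/r_n\approx N^{-1/s}$, condition (4.2) holds, and $\sum\theta_n=\infty$. The natural covers give $\mathcal H^h(K)<\infty$. A set of diameter at most $r_n$ meets at most one ball of generation $n$, so the mass distribution principle gives $\mathcal H^h(K)>0$.

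Suppose $K$ is not removable, and take $T$ as in Section 4 with $T(1)\ne0$. We select scales in the spirit of [MTV]. The numbers $M_n=\max_{|w|=n}|b_w|$ are positive and nondecreasing, and $\theta_n\le C/M_n$ by (4.5). Let $\eta=\kappa/(4A)$. Lemma 4, applied to a word attaining $M_n$, shows that
$$M_{n'}\le(1+\eta)M_n\quad\Longrightarrow\quad\sum_{l=n}^{n'}\theta_l\le C/M_n.$$
Therefore the sum of $\theta_n$ over those $n$ with $(1+\eta)^j\le M_n/M_0<(1+\eta)^{j+1}$ is at most $C(1+\eta)^{-j}/M_0$. Summing over $j\geq 0$ gives $\sum\theta_n<\infty$, a contradiction. ∎

### Proof of Theorem C

Assume first that no nonzero element of $V_1$ is central.

**The set $K_1$.** We use the drift to steer $v_w$ towards $0$. Fix a small $\epsilon>0$ and put
$$\epsilon_n=\epsilon\,2^{-\operatorname{dist}(n,\{0,1,4,9,\dots\})}.$$
Starting from $v_\emptyset=0$, define recursively, for $|w|=n$,
$$\theta_w=\epsilon_n(1-|v_w|^2),$$
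and use Lemma 2 to choose $P_w$ with $D(P_w)\cdot v_w\le-\kappa|v_w|$.

By Lemma 3(a), $v_{wi}=v_w+\theta_wg_i$, where $|g_i|\le C$ and $\frac1N\sum_ig_i\cdot v_w\le-\frac\kappa2|v_w|$. Hence
$$1-|v_{wi}|^2=(1-|v_w|^2)\Big(1-2\epsilon_n\,v_w\cdot g_i-\epsilon_n^2(1-|v_w|^2)|g_i|^2\Big).$$
For small $\epsilon$ the last factor lies in $[1/2,2]$. So $|v_{wi}|<1$, condition (4.2) holds, and the recursion continues. Call the resulting set $K_1$. By Lemma 3(b), it is not removable.

**Its measure.** Let $V_w=(1-|v_w|^2)^{-1}$. The last identity gives
$$\frac1N\sum_iV_{wi}\le V_w\big(1-\kappa\epsilon_n|v_w|+C\epsilon_n^2\big)\le\Big(1-\frac{\kappa\epsilon_n}4\Big)V_w+\kappa\epsilon_n.$$
For the second inequality, take $C\epsilon\le\kappa/4$ and treat separately the cases $|v_w|\ge1/2$ and $|v_w|<1/2$; in the latter, $V_w\le4/3$. Since $\sum\epsilon_n=\infty$, iteration shows that for every $w$,
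$$\limsup_{n\to\infty}\ \big(\text{mean of $V_z$ over the descendants $z$ of $w$ of generation $n$}\big)\le4.\tag{5.1}$$
When $n=|z|$ is a square, $r_z^s=m_zV_z/\epsilon$. Summing over the same descendants, we get
$$\liminf_{n\to\infty}\sum_zr_z^s\le4m_w/\epsilon.\tag{5.2}$$

From now on constants may depend on $N$ and $\epsilon$. By (5.2), $\mathcal H^s(K_1\cap B_w)\le Cm_w$. Since $\theta_w\le1$ and successive radii are comparable, $\mu(B(x,r))\le Cr^s$. So $0<\mathcal H^s(K_1)<\infty$.

For $x\in K_1\cap B_w$ we also have
$$\mathcal H^s(K_1\cap B(x,r_w))\le Cm_w\le C\epsilon_{|w|}\,r_w^s.$$
Since $\liminf\epsilon_n=0$, the lower $s$-density of $K_1$ vanishes everywhere. If $K_1$ met an $s$-regular set in positive measure, the Lebesgue density theorem on that set would give a point of positive lower density. So all such intersections are null.

**The set $K_0$.** Keep the same numbers $\theta_w$, but use one fixed pattern with $|D(P)|\ge\kappa$. The radii are unchanged, so the statements about measure and density also hold for $K_0$. In both sets, two points whose addresses first differ after the word $w$ are at distance comparable to $r_w$. So the natural bijection $K_0\to K_1$ is bi-Lipschitz.

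Suppose $K_0$ is not removable, and take $T$ with $T(1)\ne0$. By (4.5) and (5.2), $0<\sup_z|b_z|<\infty$. Let $\eta=\kappa/(20A)$, and choose $w$ with $(1+\eta)|b_w|\ge\sup_z|b_z|$. Lemma 4 then applies for every $n'$.

We have $\theta_l^*\le\epsilon_l$. By (5.1) and Jensen's inequality, $\bar\theta_l\ge\epsilon_l/5$ for large $l$. So the terms in Lemma 4 are eventually at least $\kappa\epsilon_l/20$. Their sum diverges, a contradiction.

**General non-abelian groups.** Split off the central part of $V_1$ orthogonally. This gives $G=G'\times\mathbb R^l$ and $L=L'+\Delta$, where $G'$ is non-abelian and has no nonzero central horizontal vector. Construct $K_0,K_1\subset G'$, and take the bi-Lipschitz equivalent sets $K_i\times[0,1]^l$.

By (5.2) in $G'$, the product of $K_i\cap B_w$ with a cube of side $r$ has $\mathcal H^s$ measure at most $Cm_wr^l$. This gives finite measure and zero lower density. The product of $\mu$ with Lebesgue measure shows that the measure is positive.

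Applying Lemma 1 to $(p,t)\mapsto\mathcal U\mu(p)$, with a cutoff supported in $G'\times(0,1)^l$, shows that $K_1\times[0,1]^l$ is not removable.

Finally, let $u$ be Lipschitz on $G$, with $Lu$ supported in $K_0\times[0,1]^l$. For $\psi\in C_c^\infty(\mathbb R^l)$, put $u_\psi=\int u\psi\,dt$ and $g=\int u\,\Delta\psi\,dt$. The distribution $\phi\mapsto Lu(\phi\otimes\psi)$ on $G'$ equals $L'u_\psi+g$ and is supported in $K_0$. In the interior of a large ball $B$, it is $L'$ of the Lipschitz function $u_\psi-\mathcal U(g1_B)$. It therefore vanishes, because $K_0$ is removable. Hence $Lu=0$. ∎

## 6. Proof of Theorem D

Realize $\mathbb H$ as $\mathbb R^3$ with
$$(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'-yx'),\qquad X=\partial_x-y\partial_t,\qquad Y=\partial_y.$$
The intrinsic graph of $\varphi:\mathbb R^2\to\mathbb R$ is $\{y=\varphi(x,t)\}$. Its *slope* is $\sigma_\varphi=\varphi_x-\varphi\varphi_t$.

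We add elongated bumps, as in Naor–Young [NY], and stop where the slope has changed too much, as in [CLY]. The new ingredient is an energy increment. Bumps of relative height $\beta$ add $O(\beta^4)$ to the variance of the slope. They add at least a multiple of $\beta^3$ to the squared $L^2$ norm of the boundary fluxes of any Lipschitz potential with a given positive charge. Since these fluxes are bounded, the charge must eventually be small.

### 6.1 Fluxes

Let $\varphi$ be smooth with $|\sigma_\varphi|\le1$. Let $\mathcal A(\varphi)$ be the set of $1$-Lipschitz functions on $\mathbb H$ that are harmonic off the graph. Each $u\in\mathcal A(\varphi)$ has *fluxes* $F=(F^+,F^-)$, with $|F^\pm|\le2$, such that
$$\int_{\pm(y-\varphi)>0}\nabla u\cdot\nabla\psi=\mp\int_{\mathbb R^2}F^\pm(x,t)\,\psi(x,\varphi(x,t),t)\,dx\,dt\tag{6.1}$$
for all compactly supported Lipschitz $\psi$.

To see this, take $\psi$ smooth and test $Lu=0$ against $\psi\,\zeta(\pm(y-\varphi)/\epsilon)$, where $\zeta$ increases from $0$ to $1$ on $[1,2]$. On the graph, $\nabla(y-\varphi)=(-\sigma_\varphi,1)$. So letting $\epsilon\to0$ bounds the left side of (6.1) by $2\int|\psi(x,\varphi,t)|\,dx\,dt$. Duality gives $F^\pm$, and mollification extends (6.1) to Lipschitz $\psi$.

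For a smooth harmonic function, both fluxes equal $Yu-\sigma_\varphi Xu$. In general, writing $[F]=F^+-F^-$, the distribution $Lu$ is the measure $[F]\,dx\,dt$ on the graph. Passing to the limit in (6.1) gives:

**Stability.** If $\varphi_j\to\varphi$ locally uniformly, all being smooth with slopes bounded by $1$, and $u_j\in\mathcal A(\varphi_j)$ converge locally uniformly to $u$, then $u\in\mathcal A(\varphi)$ and the fluxes converge weak-$*$.

### 6.2 A periodic estimate

Let $|\sigma|\le3/4$ and $\lambda\in[1/2,2]$, and let $\beta>0$ be smaller than an absolute constant. In the coordinates $x$, $\eta=y-\sigma x$, $\vartheta=\lambda(t+\sigma x^2/2)$, we have
$$Y=\partial_\eta,\qquad X':=X+\sigma Y=\partial_x-\lambda\eta\,\partial_\vartheta.$$
So translations in $(x,\vartheta)$ preserve $X$ and $Y$. The *model graph* is
$$\eta=\gamma(x,\vartheta):=\beta\sin\vartheta\,\sin\beta x.$$
Its period cell is $[0,2\pi/\beta]\times[0,2\pi]$. Its slope $\tilde\sigma=\sigma+\gamma_x-\lambda\gamma\gamma_\vartheta$ equals $\sigma+O(\beta^2)$ and has mean $\sigma$. In the next lemma, integrals and $L^2$ norms in $(x,\vartheta)$ are averages over a cell.

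**Lemma 5.** *Let $u$ be $1$-Lipschitz and harmonic off the model graph, with periodic gradient and fluxes $F$. Then for every constant $f=(f^+,f^-)$,*
$$\|F-f\|^2\ge c\beta^3[f]^2-C\beta^4,$$
*with absolute constants $c,C>0$.*

*Proof.* A period translation changes $u$ by a constant. For the $\vartheta$-period this constant is zero, because translation by $n$ periods moves points by $O(\sqrt n)$. So $u-ax$ is periodic for some $a$. Following $X'$ along $\eta=0$ shows that $|a|\le2$.

Let $\bar F$ be the mean of $F$, and put
$$b^\pm=\frac{\bar F^\pm+a\sigma}{1+\sigma^2},\qquad w^\pm=u-ax-b^\pm\eta.$$
The functions $x$ and $\eta$ are harmonic, with fluxes $-\tilde\sigma$ and $1+\sigma\tilde\sigma$. So the flux $g^\pm$ of the periodic function $w^\pm$ from the side $\pm$ has mean zero, and
$$g^\pm=F^\pm-\bar F^\pm+O(\beta^2).$$
Let $\mathcal E^\pm=\int_{\pm(\eta-\gamma)>0}|\nabla w^\pm|^2$. We treat the upper side and drop the sign; the lower side is the same. Let $w_0$ be the restriction of $w$ to the graph.

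*Energy.* Modulo periods, the slab $R\le\eta\le R+1$ has diameter at most $C/\beta$, uniformly in $R$: move along $Y$, then along $X'$, then in $\vartheta$. So $|w-c_R|\le C/\beta$ on this slab for some constant $c_R$.

Apply (6.1) for $w$, on the quotient by the periods, with test function $(w-c_R)\zeta_R(\eta)$, where $\zeta_R$ falls from $1$ to $0$ on $[R,R+1]$. Since $g$ has mean zero,
$$\int_{\gamma<\eta<R}|\nabla w|^2\le|\langle g,w_0\rangle|+\frac C\beta\Big(\int_{R<\eta<R+1}|\nabla w|^2\Big)^{1/2}.$$
The right side is bounded in $R$, so $\mathcal E<\infty$. The last term therefore tends to zero, and $\mathcal E\le|\langle g,w_0\rangle|$.

*Traces.* Let $\bar w(x,\eta)$ be the $\vartheta$-average of $w$. Put $m(x)=\int_1^2\bar w\,d\eta$, and let $\bar m$ be its mean. We claim that
$$\|w_0-m\|^2\le C\mathcal E,\qquad\|m-\bar m\|^2\le C\mathcal E/\beta.\tag{6.2}$$

Integration along $Y$ gives $\|w_0-w|_{\eta=\eta_0}\|^2\le C\mathcal E$ for $1\le\eta_0\le2$. Flowing along $X',Y,X',Y$ for times $T,1,-T,-1$ translates $\vartheta$ by $\lambda T$. These flows preserve volume, and paths starting in $1\le\eta\le2$ stay in $1\le\eta\le3$. Averaging over $0\le T\le2\pi/\lambda$ gives $\int_{1<\eta<2}|w-\bar w|^2\le C\mathcal E$. This proves the first bound.

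For $\eta>1$, the derivatives $\partial_x\bar w$ and $\partial_\eta\bar w$ are the $\vartheta$-averages of $X'w$ and $Yw$. The Fourier coefficient $h(\eta)$ of $\bar w$ at a frequency $n\beta\ne0$ satisfies
$$\sup_{\eta\geq 1}|h|^2\le2\int_1^\infty|hh'|\le\beta^{-1}\int_1^\infty\big(|h'|^2+n^2\beta^2|h|^2\big).$$
Summing over $n$ proves the second bound.

*Conclusion.* By (6.2), $\mathcal E\le\|g\|\,\|w_0-\bar m\|\le C\|g\|(\mathcal E/\beta)^{1/2}$. So $\mathcal E^\pm\le C\|g^\pm\|^2/\beta$.

On the graph, $w^+-w^-=-(b^+-b^-)\gamma$. The function $\gamma$ has norm $\beta/2$ and is orthogonal to all functions of $x$ alone. So the first bound in (6.2) gives $\beta^2(b^+-b^-)^2\le C(\mathcal E^++\mathcal E^-)$. Hence
$$\beta^3[\bar F]^2\le C\|F-\bar F\|^2+C\beta^4.$$
Since $\|F-f\|^2=\|F-\bar F\|^2+|\bar F-f|^2$, the lemma follows. ∎

### 6.3 One layer of bumps

From now on, norms are those of $L^2(I)$, where $I=(0,1)^2$.

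**Lemma 6.** *Let $\varphi\in C_c^\infty(I)$ with $|\sigma_\varphi|\le3/4$, let $O\subset I$ be open, and let $\beta$ be smaller than an absolute constant. There are $\varphi_j\to\varphi$ uniformly such that $\varphi_j-\varphi\in C_c^\infty(O)$, $|\sigma_{\varphi_j}-\sigma_\varphi|\le C\beta^2$, and $\sigma_{\varphi_j}\rightharpoonup\sigma_\varphi$ in $L^2$. Moreover, whenever $u_j\in\mathcal A(\varphi_j)$ converge locally uniformly to $u$ along a subsequence, their fluxes satisfy, along that subsequence,*
$$\liminf_j\|F_j\|^2\ge\|F\|^2+c\beta^3\int_O[F]^2-C\beta^4.$$
*The constants are absolute.*

*Proof.* On every sufficiently small square, the equation $\tau_x-\varphi\tau_t=0$ has a smooth solution with $1/2\le\tau_t\le2$: prescribe $\tau=t$ on the left side. Choose finitely many disjoint open squares of this kind in $O$. Choose smaller concentric open squares, with union $O'$, so that $|O\setminus O'|\le\beta$. Let $0\le\chi\le1$ be smooth, compactly supported in the larger squares, and equal to $1$ on $O'$. For $r=r_j\to0$, set
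$$\varphi_j=\varphi+\omega,\qquad\omega=\beta r\,\chi\,\sin(\tau/r^2)\sin(\beta x/r).$$
Then
$$\sigma_{\varphi_j}-\sigma_\varphi=(\omega_x-\varphi\omega_t)-\omega\varphi_t-\omega\omega_t,$$
which is at most $3\beta^2+O(r)$ in absolute value. We discard finitely many $j$. Weak convergence of the slopes follows from $\sigma_\varphi=\varphi_x-(\varphi^2/2)_t$.

By stability, $\|F_j\|^2=\|F\|^2+\|F_j-F\|^2+o(1)$. It remains to bound $\|F_j-F\|$ from below.

*Rescaling.* For $z=(x_0,t_0)\in O'$, put $\sigma=\sigma_\varphi(z)$ and $\lambda=\tau_t(z)$. Rescale by $p\mapsto(x_0,\varphi(z),t_0)\,\delta_rp$, and use the coordinates of §6.2. The induced map on parameters is
$$A_j(z;x,\vartheta)=\big(x_0+rx,\ \ t_0-r\varphi(z)x+r^2(\vartheta/\lambda-\sigma x^2/2)\big).$$
By (6.1), the rescaled $1$-Lipschitz functions have fluxes $F_j\circ A_j$.

Differentiating the equation for $\tau$ gives $\tau_{xx}-2\varphi\tau_{xt}+\varphi^2\tau_{tt}=\sigma_\varphi\tau_t$. So Taylor's formula yields
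$$\varphi(A_j)=\varphi(z)+r\sigma x+O(r^2),\qquad\tau(A_j)=\tau(z)+r^2\vartheta+O(r^3).$$
Thus, locally uniformly, the rescaled graph is
$$\eta=\beta\sin\big(\vartheta+\tau(z)/r^2\big)\sin\big(\beta x+\beta x_0/r\big)+o(1).$$

For a positive integer $R$, let $C_R=[0,2\pi R/\beta]\times[0,2\pi R]$ and
$$e_R(z)=\liminf_j\frac1{|C_R|}\int_{C_R}|F_j(A_j(z;x,\vartheta))-F(z)|^2\,dx\,d\vartheta.$$
The maps $z\mapsto A_j(z;x,\vartheta)$ tend to the identity in $C^1(\overline{O'})$, uniformly for $(x,\vartheta)\in C_R$. In particular, $F\circ A_j\to F$ in $L^2(O')$. Fatou's lemma and a change of variables give
$$\int_{O'}e_R\le\liminf_j\|F_j-F\|^2.\tag{6.3}$$

*Reduction to the periodic case.* Fix $z$ and $R$. Pass to a subsequence realizing $e_R(z)$, along which the two phases converge modulo $2\pi$ and the rescaled functions converge. Translate in $(x,\vartheta)$ to remove the phases. By stability, we obtain a $1$-Lipschitz function, harmonic off the model graph, whose fluxes have mean square distance at most $e_R(z)$ from $F(z)$ on a translate of $C_R$. We may take the corner of this translate in $C_1$.

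Average this function over the $R^2$ period translations that carry the corner cell to the cells of the rectangle, and normalize the average to vanish at $0$. By convexity, its fluxes satisfy the same mean square bound on the corner cell. Its gradient changes by at most $2/R$ under either generating period translation.

Now let $R\to\infty$ along a subsequence realizing $\liminf_Re_R(z)$, along which the averages and the corners converge. The limit has periodic gradient. So stability and Lemma 5 give
$$\liminf_{R\to\infty}e_R(z)\ge c\beta^3[F(z)]^2-C\beta^4.$$
Integrate over $O'$, using Fatou's lemma and (6.3). Finally, $\int_{O\setminus O'}[F]^2\le16\beta$. ∎

### 6.4 Making the capacity vanish

For continuous $\varphi$, let $\Sigma_\varphi$ be its graph over $[0,1]^2$, and let
$$\operatorname{cap}\varphi=\sup\{Lu(1):\ u\text{ is $1$-Lipschitz on }\mathbb H,\ \operatorname{spt}Lu\subset\Sigma_\varphi\}.$$
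By the Arzelà–Ascoli theorem, $\operatorname{cap}$ is upper semicontinuous under uniform convergence. By Lemma 1, $\Sigma_\varphi$ is removable if $\operatorname{cap}\varphi=0$.

**Lemma 7.** *Let $\varphi\in C_c^\infty(I)$ with $|\sigma_\varphi|\le1/2$, and let $0<\delta\le1/4$. There is $\psi\in C_c^\infty(I)$ with $|\psi-\varphi|\le\delta$, $|\sigma_\psi-\sigma_\varphi|\le\delta$ and $\operatorname{cap}\psi\le\delta$.*

*Proof.* Let $J(\psi)$ be the infimum of $\|F\|^2$ over all $1$-Lipschitz $u$ with $\operatorname{spt}Lu\subset\Sigma_\psi$ and $Lu(1)=\int_I[F]\ge\delta$. Either $J(\psi)\le8$, or there is no such $u$ and $J(\psi)=\infty$. It suffices to reach the second case.

With $c$ from Lemma 6, put $n=\lceil65/(c\beta^3\delta^2)\rceil$. Note that $n\beta^4\to0$ as $\beta\to0$. Fix $\beta$ small in terms of $\delta$.

Starting from $\psi_0=\varphi$, we construct $\psi_i$ for $i\le n$, stopping if $J(\psi_i)=\infty$, so that
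$$|\psi_i-\varphi|\le\frac{i\delta}n,\quad|\sigma_{\psi_i}-\sigma_\varphi|\le\delta,\quad\|\sigma_{\psi_i}-\sigma_\varphi\|^2\le Ci\beta^4,\quad J(\psi_i)\ge\frac{i\,c\beta^3\delta^2}8.$$
The last inequality forces us to stop by step $n$.

Given $\psi_i$, let $O=\{z\in I:|\sigma_{\psi_i}-\sigma_\varphi|<\delta/2\}$. By Chebyshev's inequality,
$$|I\setminus O|\le4Cn\beta^4/\delta^2\le\delta/8.$$
Since $|[F]|\le4$, every competitor for $J(\psi_i)$ satisfies $\int_O[F]\ge\delta/2$. Hence it satisfies $\int_O[F]^2\ge\delta^2/4$.

Apply Lemma 6 to $\psi_i$ and $O$, obtaining a sequence $\varphi_j$. Any sequence of competitors for $J(\varphi_j)$, normalized to vanish at $0$, has a subsequence converging to a competitor for $J(\psi_i)$. Therefore
$$\liminf_jJ(\varphi_j)\ge J(\psi_i)+c\beta^3\delta^2/4-C\beta^4>J(\psi_i)+c\beta^3\delta^2/8.$$
Take $\psi_{i+1}=\varphi_j$ with $j$ large. The slope changes only in $O$, and by at most $C\beta^2\le\delta/2$, so the uniform slope bound persists. The $L^2$ bound persists because the cross term $\langle\sigma_{\varphi_j}-\sigma_{\psi_i},\sigma_{\psi_i}-\sigma_\varphi\rangle$ tends to zero. ∎

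**End of the proof of Theorem D.** Fix a small $\epsilon>0$. Starting from $\varphi_0=0$, apply Lemma 7 repeatedly, with parameters $\delta_j$ satisfying $\sum\delta_j\le\epsilon$. This gives functions $\varphi_j$ with $\operatorname{cap}\varphi_j\le\delta_j$.

By upper semicontinuity, we may choose the parameters to decrease so fast that the uniform limit $\varphi$ has $\operatorname{cap}\varphi\le2\delta_j$ for every $j$. Thus $\Sigma_\varphi$ is removable.

We check the cone condition. The solutions of $t'(x)=-\varphi_j(x,t(x))$ satisfy $|t''|=|\sigma_{\varphi_j}|\le\epsilon$. The difference $g$ of two distinct solutions has constant sign on $\mathbb R$, and $|g''|\le2\epsilon$. So $|g'|^2\le4\epsilon|g|$, that is,
$$|\varphi_j(x,t_1)-\varphi_j(x,t_2)|\le2\sqrt{\epsilon|t_1-t_2|}.$$
These solutions lift to curves in the graph with velocity $X+\sigma_{\varphi_j}Y$.

Given $p,q$ in the graph, follow such a curve from $p$ to the point $q'$ with $x(q')=x(q)$. Then $|y(p)-y(q')|\le\epsilon\,d(p,q)$ and $d(q',q)\le3d(p,q)$. Also $|t(q')-t(q)|\le Cd(q',q)^2$. Hence
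$$|y(p)-y(q)|\le C\sqrt\epsilon\,d(p,q).$$
This inequality passes to the limit, so the graph of $\varphi$ is intrinsic Lipschitz with arbitrarily small constant. It is therefore $3$-regular [FS], and $0<\mathcal H^3(\Sigma_\varphi)<\infty$.

Finally, if smooth functions and their slopes both converge locally uniformly, the graph of the limit is a $C^1_{\mathbb H}$ surface [ASV]. This applies to the sequence $\varphi_j$. ∎
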